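\documentclass[12pt, reqno]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{latexsym}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\RP}{{\mathbf{RP}}}

\title{Periodic trajectories in convex billiards\\ without genericity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every $n\ge 2$, the billiard inside any smooth strictly convex closed hypersurface in $\R^{m+1}$, $m\ge 2$, has more than $(2m-1)(n-1)/6$ trajectories of period $n$. Estimates of order $mn$ were known only for generic tables or for prime periods. We prove the conjecture of Farber and Tabachnikov that there are at least $n+m-2$ such trajectories for odd $n$ and $m\ge 3$, and a conjecture of Farber on trajectories with fixed ends. We also show that primitive trajectories exist for all odd periods, and that on average their number grows at least quadratically. The method combines equivariant cohomology of configuration spaces with a study of the local cohomology of a degenerate trajectory.

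{\it MSC}: Primary 37C83; Secondary 58E05, 55R80
\end{abstract}

\section{\bf Introduction}

Let $X\subset\R^{m+1}$ be a smooth strictly convex closed hypersurface. By this we mean the $C^\infty$ boundary of a convex body, containing no straight segment; the curvature is allowed to vanish. A billiard trajectory inside $X$ is an inscribed polygonal line that obeys the law of mirror reflection at each vertex. The $n$-periodic trajectories are the inscribed $n$-gons of critical perimeter. We identify trajectories that differ only by the starting vertex or the direction, and denote the resulting number by $N(n)$. A trajectory is {\it primitive} if it is not a shorter one run several times. If $P(n)$ is the number of primitive $n$-periodic trajectories, then
\begin{equation}\label{divisors}
N(n)=\sum_{d\,|\,n}P(d).
\end{equation}

For plane billiards G. Birkhoff \cite{Bi} found two trajectories for each rotation number. In higher dimensions there is no rotation number to separate trajectories, and one has to rely on the topology of the space of polygons. This approach was initiated by I. Babenko \cite{Ba} and carried through by M. Farber and S. Tabachnikov.

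\begin{theorem}[\cite{FT1,FT2}]\label{ft}
Let $n\ge 3$ be odd.

{\rm (A)} If $m\ge 3$, then $N(n)\ge \lfloor\log_2(n-1)\rfloor+m$ for every $X$.

{\rm (B)} If $m\ge 2$ and $X$ is generic, then $N(n)\ge m(n-1)$.
\end{theorem}

It was conjectured in \cite{FT1} that the bound in (A) can be raised to $n+m-2$. For odd prime $n$, Farber \cite{F2} obtained $n$ trajectories if $m$ is odd and $(n+1)/2$ if $m$ is even. His cup-length argument is not tied to prime periods (we use it in \S \ref{low}), but it gives no growth in $m$. The best known estimate valid for all tables is due to R. Karasev.

\begin{theorem}[\cite{Ka}]\label{karasev}
If $m\ge 2$ and $n$ is an odd prime, then $N(n)\ge (m-1)(n-1)+2$ for every $X$.
\end{theorem}

Here primality is essential for the proof, which needs the cyclic group $\Z_n$ to act freely on $n$-gons. We refer to \cite{BHTZ} for a Finsler version and a survey. M. Mazzucchelli \cite{Ma} proved that there are infinitely many primitive trajectories whose periods are powers of a given prime.

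The purpose of this paper is to obtain a bound of the same order as in Theorem \ref{ft}(B) with no restriction on the table or on the period. From now on $X$ is an arbitrary smooth strictly convex closed hypersurface and $m\ge2$.

\begin{theorem}\label{main}
For every $n\ge 2$,
\[N(n)\,>\,\Big(m-\frac12\Big)\Big\lceil\frac{n-1}{3}\Big\rceil .\]
\end{theorem}

With additional arguments in low dimensions, we settle the conjecture of \cite{FT1}.

\begin{theorem}\label{conj}
Let $n\ge 3$ be odd.

{\rm (A)} If $m\ge 3$, then $N(n)\ge n+m-2$.

{\rm (B)} If $m=2$, then $N(n)\ge 3\lceil (n-1)/4\rceil+1$.
\end{theorem}

Let $S(t)=\sum_{n\le t}P(n)$ be the number of geometrically distinct periodic trajectories with at most $t$ reflections. In the plane, Birkhoff's theorem bounds $S(t)$ below by a multiple of $t^2$. In higher dimensions, summing Theorem \ref{karasev} over the primes gives only the order $t^2/\log t$. We remove the logarithm on average.

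\begin{theorem}\label{prim}
{\rm (A)} $P(n)\ge 1$ for every odd $n\ge 3$.

{\rm (B)} For every integer $M\ge 2$,
\[\sum_{n\le M}\frac{P(n)}{n^2}\ \ge\ \frac{2m-1}{\pi^2}\,(\log M-2).\]

{\rm (C)} For every integer $M\ge 2$ there is $t\in[M,M^2]$ with $S(t)>(2m-1)t^2/35$.
\end{theorem}

For trajectories with fixed ends the method recovers the generic estimates in full.

\begin{theorem}\label{ends}
{\rm (A)} For every $n\ge1$, any two distinct points of $X$ are joined by at least $n+1$ billiard trajectories with $n$ reflections.

{\rm (B)} For every even $n\ge 2$ and every $A\in X$ there are at least $mn/2$ billiard trajectories from $A$ to $A$ with $n$ reflections, counted up to the change of direction.
\end{theorem}

Statement (A) was proved for odd $m$ and conjectured for even $m$ in \cite{F1}. It is sharp, as two non-antipodal points of a round sphere show. Statement (B) was proved in \cite{F2} for generic data; for $n\ge 4$ it implies the bounds conjectured there for arbitrary data.

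We do not claim that the constant in Theorem \ref{main} is optimal, and for odd prime $n$ Theorem \ref{karasev} is stronger. We also leave open whether a quadratic bound on $S(t)$ holds for {\it all} large $t$, and whether $P(n)\ge 1$ for all even $n$.

\section{\bf Cyclic configuration spaces}\label{conf}

Since $X$ has at least $m+1$ double normals \cite{Ku}, Theorem \ref{main} holds for $n=2$, and we assume that $n\ge 3$. Following \cite{FT1}, consider the cyclic configuration space
\[G=G(X,n)=\{(x_i)_{i\in\Z_n}:\ x_i\in X,\ x_i\ne x_{i+1}\}.\]
Radial projection identifies it with $G(S^m,n)$, equivariantly with respect to the dihedral group $D_n$. Write $x_{i+1}-x_i=\ell_ie_i$ with $\ell_i>0$, $|e_i|=1$, and let $L=\sum\ell_i$. Then $N(n)$ is the number of $D_n$-orbits of critical points of $L$.

For composite $n$ the action of $D_n$ is not free. However, the reflection $T$ that replaces $x_i$ by $x_{1-i}$ is a free involution for all $n$, because it interchanges $x_0$ and $x_1$. Set $G'=G/T$, and let $w\in H^1(G';\Z_2)$ be the class of the double covering $G\to G'$.

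The next lemma is a variant of Proposition 4.1 of \cite{FT1}. It takes care of the non-compactness of $G$.

\begin{lemma}\label{proper}
There is a smooth proper $D_n$-invariant function $f:G\to\R$, bounded below, which has the same critical points as $L$ and coincides with $-L$ near them.
\end{lemma}
\noindent
{\bf Proof}. The function $g=-\sum\log\ell_i$ is proper and bounded below. We claim that there is $R$ such that none of the functions $-L+tg$, $t\ge 0$, has a critical point in $\{g\ge R\}$. At such a critical point
\begin{equation}\label{refl}
(1+t/\ell_{i-1})\,\pi_ie_{i-1}=(1+t/\ell_i)\,\pi_ie_i\quad\mbox{for all } i,
\end{equation}
where $\pi_i$ is the orthogonal projection onto $T_{x_i}X$. Suppose that $g\to\infty$ along a sequence of solutions, with $t$ allowed to vary. We may assume that all $x_i$ and $e_i$ converge. At least one side shrinks to a point, and the limit direction of a shrinking side is tangent to $X$.

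Suppose that exactly one of the two sides at some vertex shrinks. Its coefficient in (\ref{refl}) is eventually not smaller than that of the other side. So the tangential projection of the other unit vector has length tending to 1. In the limit we get a chord of positive length tangent to $X$, which contradicts strict convexity. Hence all sides shrink. Now (\ref{refl}) shows that all $e_i$ have the same limit, which is incompatible with $\sum\ell_ie_i=0$. This proves the claim.

Take $f=-L+\chi(g)$, where $\chi$ is smooth, nondecreasing, zero on $(-\infty,R]$ and unbounded. \proofend

We may assume that $N(n)$ is finite. The {\it local cohomology} of an isolated critical point $x$, with $f(x)=c$, is
\[C^\ast(x;\Lambda)=H^\ast(\{f\le c\},\{f\le c\}-x;\Lambda).\]
It depends only on the germ of $f$, and it is the same for all points of a $D_n$-orbit. We say that the trajectory $x$ is {\it visible in degree $q$} if $C^q(x;\Lambda)\ne0$ for some coefficient group $\Lambda$. A point of minimum is visible in degree 0 only.

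We recall the facts of critical point theory that we need; see \cite{Ch}. Let $Y$ be $G$ or $G'$, and $Y^c=\{f\le c\}\subset Y$. For small $\epsilon>0$, the cohomology of $(Y^{c+\epsilon},Y^{c-\epsilon})$ is the sum of the local cohomology groups of the critical points at level $c$. For a nonzero class $\alpha\in H^q(Y)$ with coefficients in a field, set
\[c(\alpha)=\inf\{c:\ \alpha|_{Y^c}\neq 0\}.\]
By the exact sequence of the pair, some trajectory at level $c(\alpha)$ is visible in degree $q$. We say that such a trajectory {\it carries} $\alpha$. The Lusternik--Schnirelman inequality reads
\begin{equation}\label{ls}
c(\alpha\beta)>c(\alpha)\quad\mbox{if}\quad \alpha\beta\ne 0,\ \deg\beta>0.
\end{equation}
Indeed, for $c=c(\alpha)$ the set $Y^{c+\epsilon}$ deforms into the union of $\{f<c-\epsilon\}$, where $\alpha$ vanishes, and finitely many disjoint open balls, where $\beta$ vanishes.

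Our plan is to find about $n$ products of length about $m$. Inequality (\ref{ls}) separates the trajectories that come from one product, and the degrees in which a trajectory can be visible separate those that come from different products. The second idea goes back to Gromoll and Meyer \cite{GM2} for closed geodesics, and local homology was applied to billiards in \cite{Ma}. The two ingredients are as follows. Here and below $h=m-1$.

\begin{theorem}\label{global}
Let $m\ge 3$. Set $\varepsilon_i=1$ if $i\equiv n \pmod 2$, and $\varepsilon_i=0$ otherwise. For each $i=0,1,\dots,n-2$ there is a class $\alpha_i\in H^{ih+\varepsilon_i}(G';\Z_2)$ such that $\alpha_iw^h\ne 0$.
\end{theorem}

\begin{theorem}\label{local}
Let $s$ be an integer with $s\equiv (n-1)h \pmod 2$. Let $x$ be an isolated critical point of $f$, visible in some degree $\le s+1$. Then $x$ is not visible in any degree $>s+2h$, and the group $C^{s+2h}(x;\Z)$ is free.
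\end{theorem}

These theorems are proved in \S \ref{coh} and \S \ref{deg}. Let us first apply them.

\medskip\noindent
{\bf Proof of Theorem \ref{main} for $m\ge3$}. For a given $i$, consider the classes
\[\alpha_iw^a,\qquad 1-\varepsilon_i\le a\le h.\]
Their degrees range from $ih+1$ to $(i+1)h+\varepsilon_i$. By (\ref{ls}), they are carried by $h+\varepsilon_i$ trajectories of different lengths. Call these trajectories the $i$-th group.

We apply Theorem \ref{local} to each of them. If $\varepsilon_i=1$, take $s=(i+1)h$, which has the required parity. If $\varepsilon_i=0$, take for $s$ whichever of $(i+1)h-1$ and $(i+1)h$ has the required parity. In both cases no member of the $i$-th group is visible in a degree $>(i+3)h$. On the other hand, for $j\ge i+3$ each member of the $j$-th group is visible in such a degree. Hence the groups with $i=0,3,6,\dots$ are pairwise disjoint. None of them contains the minimum of $f$.

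There are $K=\lceil (n-1)/3\rceil$ of these groups, and their numbers $\varepsilon_i$ alternate. Therefore
\[N(n)\ge 1+hK+\lfloor K/2\rfloor>(m-1/2)K.\]
\proofend

\noindent
{\bf Proof of Theorem \ref{conj}(A) for $m\ge4$}. For $n=3,5,7$ use Theorem \ref{karasev}. For odd $n\ge 9$ it suffices to check that $(m-1/2)K\ge n+m-3$. Since $K\ge1$, only the case $m=4$ needs checking, that is, $7K\ge 2(n+1)$. For $n=9$ and $n=11$ this holds since $K=3$ and $K=4$, respectively. For $n\ge13$ it follows from $K\ge (n-1)/3$. \proofend

The remaining cases, $m=2$ and $m=3$, are treated in \S \ref{low}.

\section{\bf Cohomological computations}\label{coh}

In this section $X$ is the unit sphere, and the coefficients are $\Z_2$ unless specified otherwise. We use one result of \cite{FT1} (Theorem 4 and Remark 3.3): for $m\ge 2$ the Poincar\'e polynomial of $G$ equals
\begin{equation}\label{poincare}
(1+t^m)(1+t^h+t^{2h}+\dots+t^{(n-2)h}).
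\end{equation}
As in \cite{Ba,FT1}, we compare it with the Morse theory of the round billiard. We repeat the computation of the Hessian, since we need it for even $n$ as well.

The critical points of $f$ are the regular, possibly star-shaped or multiple, polygons inscribed in great circles:
\[x_i=a\cos\big((i-\tfrac12)\psi\big)+b\sin\big((i-\tfrac12)\psi\big),\qquad \psi=\frac{2\pi k}{n},\quad 1\le k\le \frac n2,\]
where $(a,b)$ is an orthonormal pair in $\R^{m+1}$. For given $k$ they form a manifold $V_k$, on which $f=-n\ell$ with $\ell=2\sin(\psi/2)$. The reflection $T$ acts by $(a,b)\mapsto(a,-b)$. Set $V_k'=V_k/T$.

If $k=n/2$, then $V_k=S^m$, $V'_k=\RP^m$, and $w^m\ne0$ on $V_k'$. If $k<n/2$, then $V_k$ is the Stiefel manifold of 2-frames, whose Betti numbers add up to 4, and $V'_k$ is the projectivized tangent bundle of $S^m$. By the Leray--Hirsch theorem, $H^\ast(V'_k)$ then has the basis
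\begin{equation}\label{basis}
1,\,w,\,\dots,\,w^h,\qquad y,\,yw,\,\dots,\,yw^h,
\end{equation}
where $y$ is the pull-back of the generator of $H^m(S^m)$ under $(a,\pm b)\mapsto a$.

Vary the vertex $x_i$ by an angle $t_i$ along the great circle and by a vector $z_i\in\R^{h}$ orthogonal to its plane. The quadratic part of $f$ is
\[\frac{\ell}{8}\sum_i(t_{i+1}-t_i)^2+\frac1\ell\sum_i\big(\langle z_i,z_{i+1}\rangle-|z_i|^2\cos\psi\big).\]
The second sum has eigenvalues $\cos(2\pi r/n)-\cos(2\pi k/n)$, $r=0,\dots,n-1$, each taken $h$ times. They are negative for $k<r<n-k$ and zero for $r=k,\,n-k$. Hence all $V_k$ are nondegenerate in the sense of Bott. The index is $(n-2k-1)h$ for $k<n/2$, and 0 for $k=n/2$. In particular, it increases with the critical value.

The Betti numbers of all $V_k$ add up to $2(n-1)$. By (\ref{poincare}), the function $f$ is perfect on $G$.

\begin{lemma}\label{perfect}
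For $m\ge3$ the function $f$ is perfect on $G'$ as well.
\end{lemma}
\noindent
{\bf Proof}. Let $F_-\subset F_+\subset G'$ be the sublevel sets just below and just above a critical manifold $V'_k$ of index $q>0$. We show by induction on $q$ that the coboundary
\[\delta:H^\ast(F_-)\to H^{\ast+1}(F_+,F_-)\]
vanishes. It is a homomorphism of $\Z_2[w]$-modules. The module (\ref{basis}) has generators in degrees $0$ and $m$, and $H^\ast(\RP^m)$ has one generator, in degree 0. By the induction hypothesis and the Thom isomorphism, $H^\ast(F_-)$ is therefore generated in degrees $\le q-2h+m=q-m+2$.

Thus $\delta$ takes each generator to a class of degree $\le q$. The only nonzero class of such degree in $H^\ast(F_+,F_-)$ is the Thom class. If it were in the image of $\delta$, then its lift to $G$, the Thom class of $V_k$, would be in the image of the corresponding coboundary. This is impossible, since $f$ is perfect on $G$. \proofend

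Perfectness means that $H^\ast(F_+,F_-)\to H^\ast(F_+)$ is injective and that $H^\ast(G')\to H^\ast(F_+)$ is surjective. Consequently, it has the following corollary, which holds equally for $G$.

\medskip\noindent
$(\ast)$ {\it Let $V'$ be a critical manifold of index $q$, and $\gamma\in H^r(V')$. There is a class $\alpha\in H^{q+r}(G')$ that agrees on $F_+$ with the product of $\gamma$ and the Thom class. Any such class satisfies $\alpha\beta\ne0$ whenever $\gamma\cdot\beta|_{V'}\ne0$.}

\medskip\noindent
{\bf Proof of Theorem \ref{global}}. For $k<n/2$ put $i=n-2k-1$ and apply $(\ast)$ to $V'_k$. The classes $\gamma=1$ and $\gamma=y$ give $\alpha_i$ and $\alpha_{i+1}$, of degrees $ih$ and $(i+1)h+1$. This covers all indices except $i=0$ for even $n$. In that case take $\alpha_0=w$. \proofend

In low dimensions we need some more information.

\begin{lemma}\label{extra}
Let $n$ be odd and $0\le j\le (n-3)/2$.

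{\rm (a)} For $m=2$ there are classes $v\in H^1(G)$ and $\theta_j\in H^{2j}(G)$ with $\theta_jv^3\ne0$.

{\rm (b)} For $m=3$ there are classes $y\in H^3(G')$ and $\theta_j\in H^{4j}(G')$ with $\theta_jw^2y\ne0$. Moreover, $\theta_j$ is the reduction mod $2$ of a class $\tilde\theta_j\in H^{4j}(G';{\cal O})$, where ${\cal O}$ is a local system with fiber $\Z$ that becomes trivial on $G$.
\end{lemma}
\noindent
{\bf Proof}. Let $k=(n-1)/2-j$, so that $V_k$ has index $2jh$.

(a) Each critical manifold is a free orbit of $SO(3)$. By perfectness, there is $v\in H^1(G)$ that restricts to the generator on the manifold of minima. By (\ref{poincare}) the space $G$ is connected, so all orbit maps $SO(3)\to G$ are homotopic. Hence $v^3\ne0$ on $V_k\simeq\RP^3$. Apply $(\ast)$ to $G$ with $\gamma=1$.

(b) The vertex $x_{(n+1)/2}$ is preserved by $T$ and defines a map $G'\to S^3$. On $V_k$ this vertex equals $(-1)^ka$. So the pull-back of the generator extends the class $y$ of (\ref{basis}) to $G'$.

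The manifold $V_k=S^3\times S^2$ is simply connected. Therefore the orientation system of the negative normal bundle of $V'_k$ is either trivial or associated with the covering $V_k\to V'_k$. In either case it extends to a system ${\cal O}$ on $G'$ that is trivial on $G$. All critical manifolds above $V'_k$ have index $\ge 4j+4$, so the Thom class in $H^{4j}(F_+,F_-;{\cal O})$ extends to $(G',F_-)$. Let $\tilde\theta_j$ be its image in $H^{4j}(G';{\cal O})$. Then $\theta_jw^2y\ne0$ by $(\ast)$. \proofend

\section{\bf Degenerate trajectories}\label{deg}

In this section we prove Theorem \ref{local}. The first lemma is not specific to billiards. Results of this kind are known, cf. \cite{Ch,Da}; we give a proof because we need the statement about torsion.

\begin{lemma}\label{range}
Let $x$ be an isolated critical point of a smooth function, of index $\lambda$ and nullity $\nu$. Then either $C^\ast(x;\Z)$ is a single copy of $\Z$ in one degree, or it vanishes outside the degrees
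\[\lambda+1\le q\le\lambda+\nu-1\]
and is free in degrees $\lambda+1$ and $\lambda+\nu-1$. In the second case $x$ can be visible only in this range of degrees.
\end{lemma}
\noindent
{\bf Proof}. The case $\nu=0$ is clear. By the shifting theorem of Gromoll and Meyer \cite{GM1}, $C^{\ast+\lambda}(x;\Z)$ is the local cohomology of a function $\phi$ on $\R^\nu$ with an isolated critical point at the origin and $\phi(0)=0$.

Extend $\phi$ from a small closed ball to a smooth function on $S^\nu$. We may assume that the origin is the only critical point on the zero level. To achieve this, take a smooth $\rho\ge0$ that vanishes exactly on the ball, and replace $\phi$ by $\phi-t\rho$, where $t$ is a regular value of $\phi/\rho$. For small $\epsilon$, the origin is then the only critical point in the compact oriented manifold $W=\phi^{-1}[-\epsilon,\epsilon]$. Let $W_\pm=\phi^{-1}(\pm\epsilon)$. By Lefschetz duality,
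\begin{equation}\label{duality}
C^{q+\lambda}(x;\Z)\simeq H^q(W,W_-;\Z)\simeq H_{\nu-q}(W,W_+;\Z).
\end{equation}
These groups are finitely generated.

Consider the descending gradient flow on $W$, stopped on $W_-$. Let $\Gamma$ be the set of points that tend to the origin in backward time, and let $\Gamma_-=\Gamma\cap W_-$. The images of $W$ under the flow form a decreasing family of compact sets with intersection $W_-\cup\Gamma$. The inclusion of each of them into $W$ is a homotopy equivalence relative to $W_-$. By continuity of \v Cech cohomology,
\[H^\ast(W,W_-;\Z)\simeq\check H^\ast(\Gamma,\Gamma_-;\Z).\]
If $\Gamma_-$ is empty, then $\Gamma$ is a point and the first alternative holds. Otherwise $\Gamma$ is the one-point compactification of $\Gamma_-\times[-\epsilon,0)$, that is, the cone over $\Gamma_-$. Then $H^q(W,W_-;\Z)$ is the reduced \v Cech cohomology of $\Gamma_-$ in degree $q-1$. The groups $\check H^0$ and $\check H^1$ of a compact space have no torsion. Hence, for the pair $(W,W_-)$, the group $H^0$ vanishes and $H^1$, $H^2$ are free. It follows that $H_0=0$ and that $H_1$ is free.

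Apply the same argument to $-\phi$. Either $(W,W_+)$ has the homology of a point, and the first alternative holds by (\ref{duality}), or $H_0(W,W_+;\Z)=0$ and $H_1(W,W_+;\Z)$ is free. In the latter case (\ref{duality}) gives the second alternative. The last statement follows from the universal coefficient formula. \proofend

The inequality in the next lemma is in \cite{Ma}. The parity statement is a degenerate counterpart of the sign rule in Hill's formula \cite{BT}; similar parity restrictions appear in local Floer homology, cf. \cite{GG}.

\begin{lemma}\label{parity}
At a critical point of $f$ one has $\nu\le 2m$. If $\nu=2m$, then $\lambda\equiv (n-1)h+1\pmod 2$.
\end{lemma}
\noindent
{\bf Proof}. Orient $X$ and choose positive orthonormal bases in the spaces $T_{x_i}X$. The Hessian takes a tangent vector $(\xi_i)$ to the vector with components
\[E_i=B_{i-1}\xi_{i-1}+A_i\xi_i+B_i^{\top}\xi_{i+1}.\]
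Here $A_i$ is symmetric, and the mixed derivative $B_i:T_{x_i}X\to T_{x_{i+1}}X$ is given by
\[\langle B_i\xi,\eta\rangle=\langle p_i\xi,p_i\eta\rangle/\ell_i,\]
where $p_i$ is the orthogonal projection onto $e_i^\perp$. The vector $e_i$ is transversal to $X$ at both ends of the chord. It points inward at $x_i$ and outward at $x_{i+1}$. So $p_i$ maps both tangent spaces isomorphically onto $e_i^\perp$, with opposite orientations. Hence
\[\det B_i<0.\]

In particular, a solution $(\xi_i)_{i\in\Z}$ of the recurrence $E_i=0$ is determined by $\xi_0$ and $\xi_1$, which may be arbitrary. The kernel of the Hessian consists of the $n$-periodic solutions, so $\nu\le2m$.

Let $\nu=2m$. Then all solutions are periodic, and the subspace $\xi_0=\xi_1=0$ is a complement to the kernel. If $D$ is the matrix of the Hessian restricted to this subspace, then $\det D$ has the sign $(-1)^\lambda$. To find this sign, set $\xi_1=0$ and consider two linear maps of the variables $\xi=(\xi_2,\dots,\xi_n)$:
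\[\Phi(\xi)=(E_2,\dots,E_{n-1},\xi_n),\qquad \Psi(\xi)=(\xi_2,E_2,\dots,E_{n-1}).\]
Both are block triangular. We have $\det\Phi=\det D$, while $\det\Psi=\det B_2\cdots\det B_{n-1}$ has the sign $(-1)^n$. Writing $E=(E_2,\dots,E_{n-1})$, we get
\[\Phi\Psi^{-1}(\xi_2,E)=(E,\,U\xi_2+U'E)\]
for some matrices $U,U'$. If $E=0$, then $\xi_1,\dots,\xi_n$ extend to a solution of the recurrence. This solution is periodic, so the equation $E_1=0$ gives $\xi_n=\xi_0=-B_0^{-1}B_1^\top\xi_2$. Thus $U=-B_0^{-1}B_1^\top$, and $\det U$ has the sign $(-1)^m$. Interchanging blocks of sizes $m$ and $m(n-2)$ contributes $(-1)^{mn}$. Altogether,
\[\lambda\equiv n+m+mn\equiv (n-1)(m-1)+1\pmod 2.\]
\proofend

\noindent
{\bf Proof of Theorem \ref{local}}. In the first case of Lemma \ref{range} there is nothing to prove. In the second case the assumption gives $\lambda\le s$. If $\nu=2m$, then $\lambda\ne s$ by Lemma \ref{parity}. So $\lambda+\nu-1\le s+2m-2=s+2h$ for every value of $\nu$. Both statements now follow from Lemma \ref{range}. \proofend

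\section{\bf Billiards in 3-space and 4-space}\label{low}

Here $X$ is again arbitrary, and we complete the proofs of Theorems \ref{main} and \ref{conj}.

\medskip\noindent
{\bf The case $m=2$}. Let $n$ be odd. By Lemma \ref{extra}(a) and (\ref{ls}), the classes $\theta_jv$, $\theta_jv^2$, $\theta_jv^3$ are carried by three different trajectories, visible in degrees $2j+1$, $2j+2$, $2j+3$. By Theorem \ref{local} with $s=2j+2$, none of them is visible in a degree $>2j+4$. So the triples with even $j$ are pairwise disjoint. There are $\lceil (n-1)/4\rceil$ such triples. Adding the minimum of $f$, we get Theorem \ref{conj}(B).

Let $n$ be even. By (\ref{poincare}), for each $q=0,2,\dots,n$ some trajectory is visible in degree $q$. By Theorem \ref{local} with $s=q-1$, it is not visible in any degree $>q+1$. Hence $N(n)\ge n/2+1$.

In both cases $N(n)>(n+1)/2\ge\frac32\lceil (n-1)/3\rceil$. This completes the proof of Theorem \ref{main}. \proofend

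\noindent
{\bf The case $m=3$}. Let $n$ be odd. We have to show that $N(n)\ge n+1$, so suppose that $N(n)\le n$.

Since $S^3$ is a group, $G$ is the product of $S^3$ and the space of polygons with one vertex fixed. By \cite{F2}, \S 2, the rational cohomology of the latter space is $\Q[\sigma]/(\sigma^{n-1})$ with $\deg\sigma=2$. Thus
\[H^\ast(G;\Q)=\Q[\sigma,u]/(\sigma^{n-1},u^2),\qquad \deg u=3.\]
For each $i=1,\dots,n-1$, inequality (\ref{ls}) applies to consecutive terms of the sequence
\[1,\ \sigma,\ \dots,\ \sigma^{i-1},\ u\sigma^{i-1},\ \dots,\ u\sigma^{n-2},\]
which has $n$ terms. Hence $f$ has exactly $n$ critical values $c_0<\dots<c_{n-1}$, with a single trajectory $O_i$ at level $c_i$, and
\[c(\sigma^{i})=c_i\quad(i\le n-2),\qquad c(u\sigma^{i-1})=c_i\quad (i\ge1).\]
In particular, for $i\ge1$ the trajectory $O_i$ is visible in degree $2i+1$. Theorem \ref{local} with $s=2i-4$ gives:
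\begin{equation}\label{bottom}
\mbox{if $O_i$ is visible in degree $q$, then $q\ge 2i-2$.}
\end{equation}

Call $O_i$ {\it low} if $C^q(O_i;\Z)$ vanishes for $q>2i+2$ and is free for $q=2i+2$. The minimum $O_0$ is low. Theorem \ref{local} with $s=2i-2$ gives:
\begin{equation}\label{islow}
\mbox{if $O_i$ is visible in a degree $\le 2i-1$, then $O_i$ is low.}
\end{equation}

We claim: {\it if $0\le j\le (n-3)/2$ and $O_0,\dots,O_{2j}$ are low, then $j<(n-3)/2$, and $O_{2j+1}$, $O_{2j+2}$ are low too.} Starting from $j=0$, the claim leads to a contradiction.

Consider the classes of Lemma \ref{extra}(b). We first show that $c(\theta_j)\ge c_{2j}$. This is obvious for $j=0$, so let $j\geq 1$. Let $Y_-\subset Y_+\subset G'$ be the sublevel sets just below and just above $c_{2j-1}$. Since $O_0,\dots,O_{2j-2}$ are low, $H^q(Y_-;{\cal O})=0$ for $q>4j-2$. Therefore
\[H^{4j}(Y_+;{\cal O})\simeq H^{4j}(Y_+,Y_-;{\cal O}).\]
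This is a sum of copies of $C^{4j}(O_{2j-1};\Z)$, and it is free because $O_{2j-1}$ is low. Over $\Q$, the lift of $\tilde\theta_j$ to $G$ is a multiple of $\sigma^{2j}$. Since $c(\sigma^{2j})=c_{2j}$, it vanishes rationally on the double cover of $Y_+$. By transfer, the restriction of $\tilde\theta_j$ to $Y_+$ is a torsion class, and hence zero. So $\theta_j$ vanishes on $Y_+$, and $c(\theta_j)\ge c_{2j}$.

By (\ref{ls}),
\[c_{2j}\le c(\theta_j)<c(\theta_jw)<c(\theta_jw^2)<c(\theta_jw^2y)\le c_{n-1}.\]
Thus $2j+3\le n-1$, which gives $j<(n-3)/2$. The classes $\theta_jw$ and $\theta_jw^2$ have degrees $4j+1$ and $4j+2$. By (\ref{bottom}), their critical values do not exceed $c_{2j+1}$ and $c_{2j+2}$, respectively. So they are carried by $O_{2j+1}$ and $O_{2j+2}$, and these trajectories are low by (\ref{islow}). This proves the claim and completes the proof of Theorem \ref{conj}. \proofend

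\section{\bf Primitive trajectories}

In this section we prove Theorem \ref{prim}.

(A) Let $n\mu(n)$ be the maximum of the perimeter on $X^{n}$. A maximal polygon belongs to $G$. Otherwise $x_{i-1}=x_i\ne x_{i+1}$ for some $i$, and moving $x_i$ off the line $x_{i-1}x_{i+1}$ increases the perimeter. Thus maximal polygons are billiard trajectories.

Let $n$ be odd, and let $ab$ be a longest side of a maximal $n$-gon. Replace this side by the path $abab$. We obtain an $(n+2)$-gon of perimeter at least $(n+2)\mu(n)$. It is not a billiard trajectory: a trajectory is determined by one oriented side, so it would be 2-periodic, whereas $n+2$ is odd. Hence it is not maximal, and
\[\mu(3)<\mu(5)<\mu(7)<\dots\]
If a maximal $n$-gon were a multiple of a $d$-gon with $d<n$, then $d\ge3$ would be odd and $\mu(n)\le\mu(d)$. This is impossible, so the maximal $n$-gon is primitive.

\smallskip
(B) By Theorem \ref{main}, $N(n)\ge(2m-1)(n-1)/6$ for all $n\ge1$. By (\ref{divisors}),
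\[\frac{\pi^2}{6}\sum_{d\le M}\frac{P(d)}{d^2}\ \ge\ \sum_{n\le M}\frac{N(n)}{n^2}\ \ge\ \frac{2m-1}{6}\sum_{n\le M}\Big(\frac1n-\frac1{n^2}\Big).\]
The last sum exceeds $\log M-2$.

\smallskip
(C) Similarly,
\[\sum_{1\le r\le M^2/2}S(M^2/r)=\sum_{n\le M^2}N(n)\ \ge\ \frac{2m-1}{12}\,M^2(M^2-1)\ \ge\ \frac{2m-1}{16}\,M^4.\]
Suppose that $S(t)\le\kappa t^2$ on $[M,M^2]$. The terms with $r\le M$ add up to at most $\kappa M^4\pi^2/6$. Each of the other terms is at most $S(M)\le\kappa M^2$, so they add up to at most $\kappa M^4/2$. Since $16(\pi^2/6+1/2)<35$, we get $\kappa>(2m-1)/35$. \proofend

\section{\bf Trajectories with fixed ends}

It remains to prove Theorem \ref{ends}. Fix $x_0=A$ and $x_{n+1}=B$ in $X$. Let $G_{AB}$ be the space of sequences $(x_1,\dots,x_n)$ of points of $X$ with $x_i\ne x_{i+1}$ for $0\le i\le n$, and let $L$ be the length of the polygonal line $x_0x_1\dots x_{n+1}$.

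Lemma \ref{proper} carries over, since equations (\ref{refl}) at the vertices $x_1,\dots,x_n$ already relate all the sides. If $A\ne B$, the sides cannot all shrink. If $A=B$, the proof ends as before, and $f$ is invariant under the change of direction.

We may assume that there are finitely many critical points. A vector in the kernel of the Hessian solves the recurrence from Lemma \ref{parity} with $\xi_0=0$, so it is determined by $\xi_1$. Thus $\nu\le m$. By Lemma \ref{range}, {\it no trajectory is visible in two degrees that differ by $h$ or more.}

\smallskip
(A) For $A\ne B$ the cohomology of $G_{AB}$ is nonzero in degrees $0,h,2h,\dots,nh$, see \cite{F1} or \cite{F2}, \S 2. Classes of these $n+1$ degrees are carried by different trajectories.

\smallskip
(B) Let $A=B$ and let $n$ be even. The change of direction is a free involution. Let $G'_{AA}$ be the quotient, and $w$ the class of the double covering. It is shown in \cite{F2}, \S 3, that for the round sphere $-L$ is a $\Z_2$-perfect Bott function on $G'_{AA}$. Its critical manifolds are projective spaces $\RP^h$, covered by spheres, and their indices are $2jh$ for $0\le j<n/2$.

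As in $(\ast)$, we obtain classes $\theta_j\in H^{2jh}(G'_{AA};\Z_2)$ with $\theta_jw^h\neq0$. For arbitrary $X$, the $m$ classes $\theta_j,\theta_jw,\dots,\theta_jw^h$ are carried by trajectories of different lengths, by (\ref{ls}). Their degrees lie between $2jh$ and $(2j+1)h$, so the degrees that belong to different $j$ differ by at least $h$. Hence all $mn/2$ trajectories are distinct. \proofend

\end{document}
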